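\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[hmargin=3.7cm,vmargin=3.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hcK}{\hat{\mathcal{K}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Rigidity of Calabi-Yau threefolds with pseudoconvex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In this paper we prove a local Torelli theorem for all Calabi-Yau threefolds with strongly pseudoconvex boundary. Donaldson and Lehmann \cite{DL2} obtained such a theorem under a hypothesis of infinitesimal rigidity, and we show that their hypothesis always holds. We then turn to the global problem. We show that existence and uniqueness both fail in general, and we determine when uniqueness holds among star-shaped pseudoconvex domains in $\bC^3$.

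Throughout, $Z$ is a compact, connected, oriented $6$-manifold with non-empty boundary $M$, and all data on $Z$ are smooth up to the boundary. Following Hitchin \cite{Hitchin}, we describe a Calabi-Yau structure by the real part $\Psi$ of its nowhere-vanishing holomorphic $3$-form $\Omega=\Psi+i\hat\Psi$. The form $\Psi$ and the orientation determine the complex structure and $\hat\Psi$ algebraically, and the equations to be satisfied are $d\Psi=d\hat\Psi=0$. No K\"ahler condition is imposed. Two closed $3$-forms on $Z$ have the same \emph{enhanced boundary value} if they differ by $d\mu$, where $\mu$ is a $2$-form whose pull-back $\mu|_M$ is zero. The boundary value problem of \cite{DL2} asks for a Calabi-Yau structure with a prescribed enhanced boundary value.

The derivative of $\Psi\mapsto\hat\Psi$ is the map $J$ which multiplies forms of type $(3,0)$ and $(2,1)$ by $-i$, and their conjugates by $i$. The solutions of the linearised problem, modulo infinitesimal diffeomorphisms, therefore form the space
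\[
\cK_\Psi=\frac{\{d\mu:\ \mu\in\Omega^2(Z),\ \mu|_M=0,\ dJd\mu=0\}}{\{\Lie_w\Psi:\ w\in\Gamma(TZ),\ w=0\text{ along }M\}},
\]
and $\Psi$ is called \emph{rigid} if $\cK_\Psi=0$. For strongly pseudoconvex boundary it is proved in \cite{DL2} that $\cK_\Psi$ is finite dimensional, and that the boundary value problem is uniquely solvable near a rigid structure. Rigidity is verified there for a tube domain $B^3\times T^3$. For Stein manifolds it also follows from the criteria of \cite{DL1}, which cover Sasaki-Einstein boundaries, an explicit neighbourhood of the round sphere, and boundaries satisfying a curvature condition. Our main result removes the hypothesis altogether.

\begin{thm}\label{thm-main}
Every Calabi-Yau structure $\Psi_0$ on $Z$ with strongly pseudoconvex boundary is rigid. Consequently, each enhanced boundary value close to that of $\Psi_0$ is attained by a Calabi-Yau structure close to $\Psi_0$. Two Calabi-Yau structures close to $\Psi_0$ with the same enhanced boundary value differ by a diffeomorphism which is close to the identity and fixes $M$ pointwise.
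\end{thm}

The topologies are the $C^\infty$ topology and its quotients. Let $\cM$ be the space of Calabi-Yau structures on $Z$ with strongly pseudoconvex boundary, modulo isotopies fixing $M$. Let $\cB$ be the space of enhanced boundary values whose underlying $3$-form on $M$ is strongly pseudoconvex in the intrinsic sense of \cite{DL1}, recalled below. Since Theorem \ref{thm-main} applies at every point of $\cM$, it says that the natural map
\[
\cM\longrightarrow\cB
\]
is a local homeomorphism. Strong pseudoconvexity cannot be replaced by pseudoconvexity, or by nondegeneracy of the Levi form (Proposition \ref{prop-sharp}).

In their work on the embedding problem for closed $3$-forms \cite{DL1}, Donaldson and Lehmann introduced a finite dimensional obstruction space $\cH_M$ and raised the possibility that it vanishes for all boundaries of Stein domains. In \cite{DL2} they found that it has dimension one for $B^3\times T^3$. Theorem \ref{thm-main} leads to its computation in general.

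\begin{thm}\label{thm-H}
If $Z$ is a Calabi-Yau threefold with strongly pseudoconvex boundary and Stein interior, then $\cH_M\cong H^3(Z,M;\bR)$. In particular, let $Z\subset\bC^3$ be any strongly pseudoconvex domain with $b_3(Z)=0$. Then every small exact deformation of $\Psi|_M$ is induced by a small deformation of the embedding of $M$ in $\bC^3$.
\end{thm}

It is natural to hope that Theorem \ref{thm-main} has a global version, as the Weyl and Minkowski problems do. This is not the case.

\begin{thm}\label{thm-global}
\mbox{}
\begin{compactenum}[(i)]
\item For every $N$ there are $N$ Stein Calabi-Yau structures on $S^3\times B^3$, in a single path component of $\cM$, which have the same enhanced boundary value and no two of which are related by a diffeomorphism.
\item Let $Z$ be the Milnor fibre of $z_0^5+z_1^5+z_2^5+z_3^5$. There is a path in $\cB$ which starts in the image of $\cM$ and ends outside it.
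\end{compactenum}
\end{thm}

There is, however, a global uniqueness theorem in $\bC^3$, where we take $\Psi=\Re(dz_1dz_2dz_3)$. We call a compact domain with smooth boundary \emph{star-shaped} if the radial vector field centred at some interior point is strictly outward-pointing along the boundary.

\begin{thm}\label{thm-star}
For a star-shaped pseudoconvex domain $D_0\subset\bC^3$ the following are equivalent.
\begin{compactenum}[(i)]
\item The Levi form does not vanish identically on any non-empty open subset of $\partial D_0$.
\item If $D_1$ is a star-shaped pseudoconvex domain and $f:\partial D_0\to\partial D_1$ is an orientation-preserving diffeomorphism with $f^*(\Psi|_{\partial D_1})=\Psi|_{\partial D_0}$, then $f$ extends to a biholomorphism $D_0\to D_1$ with Jacobian determinant $1$.
\end{compactenum}
\end{thm}

We do not decide whether star-shapedness can be dropped here for strongly pseudoconvex domains, nor whether the boundary value problem on the ball is solvable throughout the component of the round sphere.

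The paper is organised as follows. Section \ref{sec-background} collects the background, including the results we take from \cite{DL1,DL2}. The nonlinear step in Theorem \ref{thm-main} is the Nash--Moser theorem of \cite{DL2}; our contribution is the proof of rigidity. On a closed manifold Hitchin \cite{Hitchin} derived rigidity from the $\partial\dbar$-lemma, and we need a version of that lemma with Dirichlet boundary conditions. To obtain it we construct, in Section \ref{sec-metric}, a complete K\"ahler metric on the interior of $Z$ minus its exceptional set. The point is that in the middle degree the boundary conditions of the problem are just enough to make the relevant forms square-integrable. Section \ref{sec-proof} combines this with the $\dbar$-Neumann theory to prove Theorem \ref{thm-main}. Section \ref{sec-def} proves Theorem \ref{thm-H} and discusses other boundaries, and Section \ref{sec-global} proves Theorems \ref{thm-global} and \ref{thm-star}.

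The $L^2$ Hodge theory of complete metrics of this kind was developed by Donnelly and Fefferman \cite{DF} and Gromov \cite{Gromov}. For the ball, the relation between middle-degree $L^2$ harmonic forms and forms on the boundary is studied in \cite{CHJ}. Our Lemma \ref{lem-L2} is a dual form of the known $\partial\dbar$-lemma for reduced $L^2$ cohomology; see \cite{Piovani} and the references there. The integral formula behind Theorem \ref{thm-star} is modelled on Herglotz's proof of the rigidity of convex surfaces \cite{Herglotz}.

\section{Background}\label{sec-background}

\subsection{Complex geometry}

We write $\sigma|_M$ for the pull-back of a form to $M$, and $\sigma\|_M$ for its restriction as a section of $\Lambda^*T^*Z$ along $M$. We write $\sigma|_H$ for its restriction to the complex tangent bundle $H\subset TM$. The forms with $\sigma|_M=0$ compute the real cohomology $H^*(Z,M)$. So two closed $3$-forms with the same pull-back to $M$ have the same enhanced boundary value exactly when their difference is zero in $H^3(Z,M)$.

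For a Calabi-Yau structure, $\Psi\wedge\hat\Psi$ is a positive volume form. The map $w\mapsto i_w\Psi$ identifies $TZ$ with the real forms in $\Lambda^{2,0}\oplus\Lambda^{0,2}$, and $\Lie_w\Psi=d(i_w\Psi)$. Any real $3$-form can be written as $\rho=\phi+\bar\phi$ with $\phi\in\Omega^{3,0}\oplus\Omega^{2,1}$, and then
\begin{equation}\label{eq-J}
J\rho=-i\phi+i\bar\phi,\qquad dJ\rho=-2i\,d\phi\quad\text{if }d\rho=0.
\end{equation}
If $G^*\Psi=\Psi'$ for a diffeomorphism $G$, then $G^*\hat\Psi=\pm\hat\Psi'$, with the plus sign when $G$ preserves orientation.

We fix a defining function $r$ for $M$ which is negative in the interior. When the boundary is strongly pseudoconvex we choose $r$ with $i\partial\dbar r>0$ near $M$.

\subsection{Geometry on the boundary}

We recall the structure described in \cite{DL1}. Only a collar neighbourhood of $M$ is involved. Put $\psi=\Psi|_M$ and $\hat\psi=\hat\Psi|_M$. On the tangent space at a boundary point choose complex coordinates $w_0=x_0+iy_0,w_1,w_2$ such that $\Omega=dw_0dw_1dw_2$ and $dr$ is a negative multiple of $dy_0$. Then
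\begin{equation}\label{eq-model}
\Omega|_M=dx_0\wedge dw_1\wedge dw_2 .
\end{equation}
The boundary orientation is given by $dx_0$ followed by the complex orientation of $H$, and $dx_0$ is a positive multiple of $i(\dbar r-\partial r)|_M$.

It follows from \eqref{eq-model} that the covectors $\theta$ with $\theta\wedge\psi=0$ form the annihilator of $H$. For a nowhere-zero $1$-form $\theta$ of this kind we have
\[
\psi=\theta\wedge\alpha,\qquad\hat\psi=\theta\wedge\beta,\qquad\alpha,\beta\in\Gamma(\Lambda^2H^*),
\]
and we fix the sign of $\theta$ by requiring $\theta\wedge\alpha^2>0$. Thus $\theta$, $\alpha$ and $\omega=d\theta|_H$ can be chosen knowing only $\psi$ and the orientation of $M$. The complex structure on $H$ is the one for which $\alpha+i\beta$ has type $(2,0)$. The form $\omega$ is a positive multiple of the Levi form $i\partial\dbar r|_H$.

Define an inner product of signature $(3,3)$ on $\Lambda^2H^*$ by $\sigma\wedge\tau=(\sigma\cdot\tau)\,\alpha^2$. Then $\alpha,\beta$ are orthonormal. Their orthogonal complement is the space of real $(1,1)$-forms, which has signature $(1,3)$ and contains $\omega$. A real $(1,1)$-form $\gamma$ is semidefinite if and only if $\gamma\cdot\gamma\geq0$. If $w$ is an outward-pointing vector, the same coordinates give
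\begin{equation}\label{eq-support}
(i_w\Psi)|_H=q\alpha+p\beta\qquad\text{with }p>0.
\end{equation}

A closed $3$-form $\psi$ on $M$ is called \emph{strongly pseudoconvex} if it can be written as $\theta\wedge\alpha$, where $\theta\wedge\alpha^2$ is nowhere zero and $\theta\wedge(d\theta)^2$ is a positive multiple of it. This is an open condition \cite{DL1}. For a strongly pseudoconvex boundary the obstruction space is
\[
\cH_M=\{\gamma\in\Gamma(\Lambda^2H^*):\ \gamma\cdot\omega=\gamma\cdot\alpha=\gamma\cdot\beta=0,\ d(\theta\wedge\gamma)=0\}.
\]

\begin{lemma}\label{lem-compare}
Suppose that two Calabi-Yau structures with pseudoconvex boundary induce the same $\psi$ on the oriented manifold $M$. Write their imaginary parts on $M$ as $\theta\wedge\beta_0$ and $\theta\wedge\beta_1$. Then $\beta_0\cdot\beta_1\geq1$ at every point where $\omega\neq0$.
\end{lemma}

\begin{proof}
Write $\beta_1=c\beta_0+\gamma$, where $c=\beta_0\cdot\beta_1$ and $\gamma$ is orthogonal to $\alpha$ and $\beta_0$. In this space of signature $(1,3)$, the form $\gamma$ is orthogonal to the non-zero form $\omega$, and $\omega\cdot\omega\geq0$. Hence $\gamma\cdot\gamma\leq0$, and $c^2=1-\gamma\cdot\gamma\geq1$.

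Suppose that $c\leq-1$. The path $\beta(s)=(1-s^2\gamma\cdot\gamma)^{1/2}\beta_0-s\gamma$, $0\leq s\leq1$, joins $\beta_0$ to $-\beta_1$ through unit vectors orthogonal to $\alpha$ and $\omega$. For each of the complex structures defined by $\alpha+i\beta(s)$, the form $\omega$ is a non-zero semidefinite $(1,1)$-form, so its sign does not change along the path. Thus $\omega\geq0$ for the structure defined by $\alpha-i\beta_1$. By pseudoconvexity $\omega\geq0$ also for the conjugate structure, defined by $\alpha+i\beta_1$. This contradicts $\omega\neq0$.
\end{proof}

\subsection{The results of Donaldson and Lehmann}

The infinitesimal deformations which fix $\psi$, but not necessarily its enhancement, form the space
\[
\hcK_\Psi=\frac{\{\rho\in\Omega^3(Z):\ d\rho=dJ\rho=0,\ \rho|_M=0\}}{\{\Lie_w\Psi:\ w=0\text{ along }M\}}.
\]
The natural map $\hcK_\Psi\to H^3(Z,M)$ has kernel $\cK_\Psi$.

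\begin{proposition}[Donaldson--Lehmann]\label{prop-DL}
Let $\Psi_0$ be a Calabi-Yau structure on $Z$ with strongly pseudoconvex boundary.
\begin{compactenum}[(i)]
\item \cite[Theorem 1]{DL2} If $\Psi_0$ is rigid, then the existence and uniqueness assertions of Theorem \ref{thm-main} hold.
\item \cite[Section 3.2]{DL2} If $\Psi_0$ is rigid, then every exact real $(2,2)$-form equals $dJd\mu$ for a real $2$-form $\mu$ with $\mu|_M=0$.
\item \cite[Section 4.1]{DL2} If the interior of $Z$ is Stein, then $\rho\mapsto (J\rho)|_M$ induces an isomorphism from $\hcK_{\Psi_0}$ to $\theta\wedge\cH_M$.
\item \cite[Theorem 1]{DL1} If $Z$ is a domain in $\bC^3$ and $\cH_M=0$, then every closed $3$-form on $M$ which is cohomologous and sufficiently close to $\Psi_0|_M$ is induced by an embedding close to the inclusion.
\end{compactenum}
\end{proposition}

\subsection{Two lemmas from Hodge theory}

The first lemma is a standard consequence of the solution of the $\dbar$-Neumann problem.

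\begin{lemma}\label{lem-duality}
Let $Z$ be a compact complex threefold with strongly pseudoconvex boundary, and let $\phi\in\Omega^{2,1}(Z)$. Suppose that $\int_Z\phi\wedge\chi=0$ for all $\dbar$-closed $\chi\in\Omega^{1,2}(Z)$. Then $\phi=\dbar u$ for some $u\in\Omega^{2,0}(Z)$ with $u\|_M=0$.
\end{lemma}

\begin{proof}
Choose a Hermitian metric on $Z$ and let $\bar*$ be its conjugate-linear Hodge star, so that $\dbar^*=-\bar*\,\dbar\,\bar*$. By hypothesis the $(1,2)$-form $\xi=\bar*\phi$ is orthogonal to all smooth $\dbar$-closed forms. The $\dbar$-Neumann theory \cite{FK} (see also \cite[Section 1.3]{DL2}) gives an orthogonal decomposition
\[
\xi=\xi_0+\dbar^*\nu,
\]
where $\xi_0$ and $\nu$ are smooth up to the boundary, $\dbar\xi_0=0$, and $\nu\in\Omega^{1,3}(Z)$ lies in the domain of $\dbar^*$. In bidegree $(1,3)$ the last condition means that $\nu\|_M=0$. Since $\xi$ is orthogonal to $\xi_0$, we have $\xi_0=0$, and we can take $u=-\bar*\nu$.
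\end{proof}

The second lemma is the only place where the K\"ahler identities are used.

\begin{lemma}\label{lem-L2}
Let $X$ be a complete K\"ahler threefold. Let $\sigma$ and $\chi$ be smooth forms of types $(1,1)$ and $(1,2)$ with $\partial\dbar\sigma=0$ and $\dbar\chi=0$. If $\sigma$, $\partial\sigma$ and $\chi$ are in $L^2$, then $\int_X\partial\sigma\wedge\chi=0$.
\end{lemma}

\begin{proof}
Projecting orthogonally, write $\chi=\chi_0+\lim\dbar\zeta_j$ in $L^2$. Here the $\zeta_j$ are smooth compactly supported $(1,1)$-forms, and $\chi_0$ is orthogonal to $\dbar\zeta$ for all such forms $\zeta$. Since $\partial\sigma$ is closed, $\int\partial\sigma\wedge\dbar\zeta_j=\int\partial\sigma\wedge d\zeta_j=0$. It remains to treat $\chi_0$.

We have $\dbar\chi_0=0$ and $\dbar^*\chi_0=0$ weakly. So $\chi_0$ is smooth, and by the K\"ahler identities it is annihilated by the Hodge Laplacian. On a complete manifold an $L^2$ harmonic form is closed \cite[Section 1.1]{Gromov}, so $d\chi_0=0$. Completeness also provides compactly supported functions $0\leq c_j\leq1$ with $c_j\to1$ pointwise and $\sup|dc_j|\to0$. For reasons of type $\dbar\sigma\wedge\chi_0=0$, so
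\[
0=\int_Xd(c_j\,\sigma\wedge\chi_0)=\int_Xdc_j\wedge\sigma\wedge\chi_0+\int_Xc_j\,\partial\sigma\wedge\chi_0 .
\]
Both $|\sigma||\chi_0|$ and $|\partial\sigma||\chi_0|$ are integrable, and the result follows on letting $j\to\infty$.
\end{proof}

\section{A complete K\"ahler metric}\label{sec-metric}

In this section $Z$ is any compact connected complex threefold with non-empty strongly pseudoconvex boundary, and $h$ is a Hermitian metric on $Z$ with fundamental form $\omega_h$.

The function $-\log(-r)$ exhausts the interior $Z^\circ$ and is strictly plurisubharmonic outside a compact set. So $Z^\circ$ is $1$-convex, and the union $S$ of its compact irreducible analytic subsets of positive dimension is a compact analytic set, the exceptional set \cite{Grauert}. It has measure zero, and it is empty when $Z^\circ$ is Stein. Although $Z^\circ$ need not be K\"ahler, a theorem of Col\c{t}oiu and Mihalache \cite{CM} provides a strongly plurisubharmonic exhaustion function
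\[
\varphi:Z^\circ\to[-\infty,\infty)
\]
which equals $-\infty$ exactly on $S$ and is smooth outside $S$. Strong plurisubharmonicity implies that for each compact $K\subset Z^\circ$ there is $c>0$ with $i\partial\dbar\varphi\geq c\,\omega_h$ on $K\setminus S$. By upper semicontinuity, $\varphi$ tends to $-\infty$ at $S$.

\begin{proposition}\label{prop-metric}
There is a complete K\"ahler metric $g$ on $X=Z^\circ\setminus S$ such that:
\begin{compactenum}[(i)]
\item $g\geq c\,h$ for a constant $c>0$;
\item for each compact $K\subset Z^\circ$, the set $K\setminus S$ has finite volume;
\item near $M$ the K\"ahler form $\omega_g$ is a positive constant multiple of $-i\partial\dbar\log(-r)$.
\end{compactenum}
\end{proposition}

\begin{proof}
Choose $\epsilon>0$ so that $\{r\geq-4\epsilon\}$ is disjoint from $S$, and $dr\neq0$ and $i\partial\dbar r>0$ on this set. After subtracting a constant we have $\varphi\leq-1$ on $\{r\leq-2\epsilon\}$. On this region, away from $S$, put $\ell=\log(-\varphi)$. Then
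\begin{equation}\label{eq-lower}
i\partial\dbar(\varphi-\ell)=\Big(1+\frac1{|\varphi|}\Big)\,i\partial\dbar\varphi+i\partial\ell\wedge\dbar\ell\ \geq\ c\,\omega_h+i\partial\ell\wedge\dbar\ell .
\end{equation}
Let $\lambda$ be a cut-off function equal to $1$ on $\{r\leq-3\epsilon\}$ and supported in $\{r<-2\epsilon\}$. Let $m$ be a smooth nondecreasing function on $(-\infty,0)$ which vanishes precisely on $(-\infty,-4\epsilon]$ and equals $1$ on $[-\epsilon,0)$. Let $\kappa$ be a primitive of $m(x)/|x|$. Then $\kappa$ is convex, so $\kappa(r)$ is plurisubharmonic on $Z^\circ$, and strictly so where $r>-4\epsilon$. For a constant $C>0$ set
\[
U=\lambda\,(\varphi-\ell)+C\kappa(r),\qquad\omega_g=i\partial\dbar U .
\]
This form is positive on $\{r\leq-3\epsilon\}\setminus S$ by \eqref{eq-lower}. It is positive on $\{r\geq-2\epsilon\}$ because $\lambda$ vanishes there. On the compact region in between it is positive if $C$ is large. Near $M$ we have
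\begin{equation}\label{eq-metric}
\omega_g=C\Big(\frac{i\partial\dbar r}{|r|}+\frac{i\partial r\wedge\dbar r}{r^2}\Big).
\end{equation}
This gives (i) and (iii). By \eqref{eq-lower} and \eqref{eq-metric}, the proper function $\lambda\ell-\log(-r)$ on $X$ has bounded gradient, so $g$ is complete.

For (ii), write $\omega_g=d\vartheta$ with $\vartheta=\frac i2(\dbar U-\partial U)$. Let $-k$ be a regular value of $U$, with $k$ large. Since $U\to-\infty$ at $S$, the set $X_k=\{r\leq-3\epsilon,\ U\geq-k\}$ is compact in $X$, and
\[
\int_{X_k}\omega_g^3=\int_{\{r=-3\epsilon\}}\vartheta\wedge\omega_g^2-\int_{\{U=-k\}}\vartheta\wedge\omega_g^2 .
\]
Here each level set is oriented as the boundary of the corresponding sublevel set. The last integral is non-negative, because $dU\wedge\vartheta\wedge\omega_g^2=i\partial U\wedge\dbar U\wedge\omega_g^2\geq0$. So the volume of $X_k$ is bounded independently of $k$, which proves (ii).
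\end{proof}

\begin{lemma}\label{lem-integrable}
The following smooth forms on $Z$ are square-integrable on $(X,g)$:
\begin{compactenum}[(i)]
\item $2$-forms $\sigma$ with $\sigma\|_M=0$;
\item $3$-forms $\chi$ with $\chi|_H=0$.
\end{compactenum}
\end{lemma}

\begin{proof}
By Proposition \ref{prop-metric} (i), a smooth form on $Z$ is bounded with respect to $g$. By Proposition \ref{prop-metric} (ii), it is then square-integrable away from $M$.

Near a boundary point choose a smooth frame $e^0,e^1,e^2$ for $\Lambda^{1,0}$ which is unitary for $i\partial\dbar r$, with $e^0$ proportional to $\partial r$. By \eqref{eq-metric} this frame is $g$-orthogonal and
\[
|e^0|_g^2\asymp r^2,\qquad|e^1|^2_g\asymp|e^2|^2_g\asymp|r|,\qquad\mathrm{vol}_g\asymp r^{-4}\,\mathrm{vol}_h .
\]
Consider a monomial of degree $k$ in the $e^j$ and $\bar e^j$, of which $l$ factors are $e^0$ or $\bar e^0$. Its squared norm is comparable to $|r|^{k+l}$. In case (i) we have $k=2$ and all coefficients are $O(r)$, so $|\sigma|_g^2=O(r^4)$. In case (ii) we have $k=3$. The terms with $l\geq1$ have squared norm $O(r^4)$. Those with $l=0$ have coefficients vanishing on $M$, and so have squared norm $O(|r|^5)$. In both cases the squared norm times $\mathrm{vol}_g$ is bounded by a multiple of $\mathrm{vol}_h$.
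\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

\subsection{A $\partial\dbar$-lemma with Dirichlet boundary conditions}

The following statement does not involve a Calabi-Yau structure.

\begin{proposition}\label{prop-ddbar}
Let $Z$ be a compact connected complex threefold with non-empty strongly pseudoconvex boundary. Suppose that $\sigma\in\Omega^{1,1}(Z)$ satisfies
\[
\partial\dbar\sigma=0,\qquad\sigma\|_M=0 .
\]
Then there is $u\in\Omega^{2,0}(Z)$ with $du=\partial\sigma$ and $u\|_M=0$.
\end{proposition}

\begin{proof}
Write $\sigma=rs$ with $s$ smooth. Along $M$ we have $\partial\sigma=\partial r\wedge s$, so $(\partial\sigma)|_H=0$. By Lemma \ref{lem-integrable}, both $\sigma$ and $\partial\sigma$ are in $L^2(X,g)$. We claim that
\begin{equation}\label{eq-orth}
\int_Z\partial\sigma\wedge\chi=0\qquad\text{for all }\chi\in\Omega^{1,2}(Z)\text{ with }\dbar\chi=0 .
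\end{equation}

A general $\chi$ is not square-integrable, so we first correct it. The Levi form is nondegenerate and $H$ has complex rank two. Hence the wedge product with $\dbar\partial r|_H$ is an isomorphism $\Lambda^{0,1}H^*\to\Lambda^{1,2}H^*$, and there is $\eta\in\Omega^{0,1}(Z)$ with $(\dbar\partial r\wedge\eta)|_H=\chi|_H$. Put
\[
\zeta=\partial r\wedge\eta,\qquad\chi'=\chi-\dbar\zeta=\chi-\dbar\partial r\wedge\eta+\partial r\wedge\dbar\eta .
\]
Then $\dbar\chi'=0$ and $\chi'|_H=0$, so $\chi'\in L^2(X,g)$ by Lemma \ref{lem-integrable}. Since $S$ has measure zero, Lemma \ref{lem-L2} gives
\[
\int_Z\partial\sigma\wedge\chi'=\int_X\partial\sigma\wedge\chi'=0 .
\]
The correction term does not contribute either. As $\partial\sigma$ is closed and $\partial\sigma\wedge\partial\zeta=0$ by type,
\[
\int_Z\partial\sigma\wedge\dbar\zeta=-\int_M\partial\sigma\wedge\zeta=-\int_M\partial r\wedge s\wedge\partial r\wedge\eta=0 .
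\]
This proves \eqref{eq-orth}.

By Lemma \ref{lem-duality} there is $u\in\Omega^{2,0}(Z)$ with $\dbar u=\partial\sigma$ and $u\|_M=0$. The $(3,0)$-form $\partial u$ is closed, since $\dbar\partial u=-\partial\partial\sigma=0$. Therefore
\[
\int_Z\partial u\wedge\overline{\partial u}=\int_Zdu\wedge\overline{\partial u}=\int_Mu\wedge\overline{\partial u}=0 .
\]
The first integral is a non-zero multiple of $\|\partial u\|^2_{L^2}$. So $\partial u=0$ and $du=\partial\sigma$.
\end{proof}

\subsection{Rigidity}

Let $\Psi_0$ be as in Theorem \ref{thm-main}, and let $\mu$ be a real $2$-form with $\mu|_M=0$ and $dJd\mu=0$. Along $M$ we have $\mu=dr\wedge\eta$ for some real $1$-form $\eta$ on $Z$. Replacing $\mu$ by $\mu-d(r\eta)$ leaves $d\mu$ unchanged and arranges that $\mu\|_M=0$. Decompose
\[
\mu=\tau+\sigma+\bar\tau,\qquad\tau\in\Omega^{2,0}(Z),\quad\sigma=\bar\sigma\in\Omega^{1,1}(Z).
\]
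Then $\tau\|_M=0$ and $\sigma\|_M=0$. We have $d\mu=\phi+\bar\phi$ with $\phi=d\tau+\partial\sigma$, so \eqref{eq-J} gives $0=dJd\mu=2i\partial\dbar\sigma$. Let $u$ be the form provided by Proposition \ref{prop-ddbar}. Then $\phi=d(\tau+u)$.

Define a vector field $w$ by $i_w\Psi_0=2\Re(\tau+u)$. It vanishes along $M$, and
\[
d\mu=d(i_w\Psi_0)=\Lie_w\Psi_0 .
\]
Hence $\cK_{\Psi_0}=0$. The remaining assertions of Theorem \ref{thm-main} follow from Proposition \ref{prop-DL} (i). \qed

\section{The deformation space}\label{sec-def}

\subsection{Infinitesimal deformations with fixed boundary form}

\begin{proposition}\label{prop-Khat}
For every Calabi-Yau structure $\Psi$ with strongly pseudoconvex boundary, the map $\hcK_\Psi\to H^3(Z,M)$ is an isomorphism.
\end{proposition}

\begin{proof}
Injectivity is the rigidity in Theorem \ref{thm-main}. For surjectivity, represent a given class by a closed real $3$-form $\rho=\phi+\bar\phi$ with $\rho|_M=0$, where $\phi\in\Omega^{3,0}\oplus\Omega^{2,1}$. Comparing types in $d\phi=-d\bar\phi$ shows that $d\phi$ has type $(2,2)$. By \eqref{eq-J}, $dJ\rho$ is then an exact real $(2,2)$-form. Since $\Psi$ is rigid, Proposition \ref{prop-DL} (ii) gives $\mu$ with $\mu|_M=0$ and $dJd\mu=dJ\rho$. The form $\rho-d\mu$ defines an element of $\hcK_\Psi$ which maps to the given class.
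\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-H}]
Propositions \ref{prop-DL} (iii) and \ref{prop-Khat} give $\cH_M\cong\hcK_\Psi\cong H^3(Z,M)$. By Poincar\'e--Lefschetz duality this space has dimension $b_3(Z)$. A strongly pseudoconvex domain in $\bC^3$ is Stein, so the last assertion follows from Proposition \ref{prop-DL} (iv).
\end{proof}

\subsection{Other boundaries}

\begin{proposition}\label{prop-sharp}
Suppose that either
\begin{compactenum}[(i)]
\item $(Z,\Psi)$ is a Calabi-Yau threefold whose Levi form vanishes on a non-empty open subset of $M$, or
\item $Z$ is the shell $\{1\leq|z|\leq2\}\subset\bC^3$ with its standard form $\Psi$.
\end{compactenum}
Then there is a smooth family of Calabi-Yau structures $\Psi_t$, with $\Psi_0=\Psi$ and constant enhanced boundary value, such that for small $t\neq0$ no diffeomorphism fixing $M$ pointwise takes $\Psi$ to $\Psi_t$. In case (i) there are also diffeomorphisms $f_t$ of $M$, isotopic to the identity, with $f_t^*\psi=\psi$ and $f_t^*\hat\psi\neq\hat\psi$.
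\end{proposition}

\begin{proof}
(i) Where the Levi form vanishes, $H$ is integrable. Choose a product chart on $M$ in which $H=\ker dx$, and write $\Omega|_M=dx\wedge(\alpha+i\beta)$ there. Take a non-zero function $k$ with compact support in the chart, and define a section $w$ of $H$ by $i_w\alpha=dk|_H$. Then $i_w\psi=d(k\,dx)$ is exact, so $\Lie_w\psi=0$.

Suppose that $\Lie_w\hat\psi$ vanished too. Then $w$ would be a compactly supported holomorphic vector field on each leaf of the chart. It would therefore be zero, and this would force $k=0$. So the flow $f_t$ of $w$ satisfies $f_t^*\psi=\psi$ and $f_t^*\hat\psi\neq\hat\psi$ for small $t\neq0$.

Extend $w$ over $Z$, let $G_t$ be its flow and put $\Psi_t=G_t^*\Psi$. Then $\Psi_t-\Psi=d\mu_t$, where $\mu_t=\int_0^tG_s^*(i_w\Psi)\,ds$. Since $\mu_t|_M$ is exact, we can subtract an exact form from $\mu_t$ to make it zero. So the enhanced boundary value is constant. But $\hat\Psi_t|_M=f_t^*\hat\psi$, whereas a diffeomorphism fixing $M$ pointwise leaves $\hat\psi$ unchanged.

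(ii) Fix a non-zero $e\in\bC^3$ and a function $\lambda$ equal to $1$ near the inner sphere and to $0$ near the outer sphere. For small $t$ the map $G_t(z)=z+t\lambda(z)e$ is an embedding of $Z$ in $\bC^3$, and we put $\Psi_t=G_t^*\Psi$. This agrees with $\Psi$ near $M$, and $H^3(Z,M)=0$, so the enhanced boundary value is constant. Suppose that $\Psi_t=G^*\Psi$, with $G$ fixing $M$ pointwise. Then $G_t\circ G^{-1}:Z\to\bC^3$ is holomorphic and is the identity on the outer sphere, so it is the identity everywhere. On the inner sphere it is translation by $te$, so $t=0$.
\end{proof}

Case (i) includes convex domains in $\bC^3$ whose boundary has a flat piece. In case (ii) the Levi form is nondegenerate everywhere.

\section{The global problem}\label{sec-global}

\subsection{Star-shaped domains}

\begin{proof}[Proof of Theorem \ref{thm-star}]
Suppose that (i) fails. Take $D_1=D_0$ and let $f$ be one of the maps $f_t$ in Proposition \ref{prop-sharp}. A holomorphic extension with Jacobian determinant $1$ would preserve $\hat\psi$, so (ii) fails.

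Now assume (i), and let $f$ be as in (ii). Use $f$ to identify both boundaries with $M=\partial D_0$, which is a $5$-sphere. The two domains induce the same $\psi=\theta\wedge\alpha$ and the same $\omega$, and they induce imaginary parts $\hat\psi_j=\theta\wedge\beta_j$ for $j=0,1$. The set where $\omega\neq0$ is dense, so Lemma \ref{lem-compare} shows that
\[
c:=\beta_0\cdot\beta_1\geq1\qquad\text{on all of }M .
\]
Let $E_j$ be the outward-pointing radial field of $D_j$, and let $a_j$ be the $2$-form on $M$ induced by $\frac13i_{E_j}\Psi$. Then $da_j=\psi$, and by \eqref{eq-support} we have $a_j|_H=q_j\alpha+p_j\beta_j$ with $p_j>0$. The form $a_0-a_1$ is closed, hence exact, and $\hat\psi_1-\hat\psi_0$ is closed. Therefore
\[
0=\int_M(a_0-a_1)\wedge(\hat\psi_1-\hat\psi_0)=\int_M(p_0+p_1)(c-1)\,\theta\wedge\alpha^2 ,
\]
and so $c=1$ everywhere.

It follows that $\gamma=\beta_1-\beta_0$ is orthogonal to $\alpha$ and $\beta_0$, and that $\gamma\cdot\gamma=0$. Thus at each point $\gamma$ is a semidefinite $(1,1)$-form for the complex structure of $\partial D_0$. Moreover $\delta=\theta\wedge\gamma=\hat\psi_1-\hat\psi_0$ is closed. We show that $\delta=0$.

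Let $d\nu$ be the restriction of the Euclidean K\"ahler form to $\partial D_0$, and define a smooth function $m$ by $\delta\wedge d\nu=m\,\theta\wedge\alpha^2$. This function is a positive multiple of the trace of $\gamma$. Since $\gamma$ is semidefinite, $|\delta|\leq C|m|$. Let $\lambda$ be a smooth function on $\bR$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\lambda_\epsilon=\lambda(m/\epsilon)$. By Stokes' theorem,
\[
\int_M\lambda_\epsilon\,m\,\theta\wedge\alpha^2=\int_Md\lambda_\epsilon\wedge\delta\wedge\nu .
\]
The integrand on the right is supported in $\{\epsilon\leq m\leq2\epsilon\}$, a set whose measure tends to zero with $\epsilon$. It is uniformly bounded, because $|d\lambda_\epsilon|=O(\epsilon^{-1})$ and $|\delta|=O(\epsilon)$ there. Letting $\epsilon\to0$ shows that $m\leq0$. The same argument applies to $-\delta$, so $m=0$ and $\delta=0$.

We have shown that $f$ preserves the boundary values of $\Omega$, so it is a CR map. By the Hartogs--Bochner theorem \cite[Chapter IV]{Range} it extends to a smooth map $F:D_0\to\bC^3$ which is holomorphic in the interior. The Jacobian determinant of $F$ is $1$ on $M$, and hence everywhere. So $F$ is an orientation-preserving local diffeomorphism, and the number of preimages of a point not on $\partial D_1$ is the degree of $f$ about that point. This degree is $1$ inside $D_1$ and $0$ outside. As $F$ is open on the interior, no interior point maps to $\partial D_1$. Thus $F$ is a biholomorphism onto $D_1$.
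\end{proof}

\subsection{An example: $S^3\times B^3$}

We prove Theorem \ref{thm-global} (i). The mechanism is the classical monodromy of the family of quadrics $z\cdot z=t$, which changes the enhancement without changing the boundary form.

On the quadric $Q=\{z\in\bC^4:z\cdot z=1\}$ we have the nowhere-vanishing holomorphic $3$-form $\Theta_z=\det(z,\cdot,\cdot,\cdot)$. Let $Z\cong S^3\times B^3$ be the unit disc bundle in $TS^3$. We write its points as $(u,sv)$, with $u,v\in\bR^4$ orthonormal and $0\leq s\leq1$. For $\zeta=\tau+i\eta$ with $\eta>0$, define a smooth map
\[
F_\zeta:Z\to Q,\qquad F_\zeta(u,sv)=u\cos\frac{s\zeta}2+v\sin\frac{s\zeta}2 .
\]
For $\tau=0$ this is the standard diffeomorphism onto the strongly pseudoconvex Stein domain $Q\cap\{|z|^2\leq\cosh\eta\}$. In general $F_\zeta$ is the composite of $F_{i\eta}$ with the geodesic flow for time $\tau/2$. Orienting $Z$ by these maps, we obtain a connected family of Stein Calabi-Yau structures
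\[
\Psi_{t,\zeta}=\Re(t\,F_\zeta^*\Theta),\qquad t\in\bC^*,\ \Im\zeta>0 .
\]

Complete $(u,v)$ locally to an oriented orthonormal frame $(u,v,e_2,e_3)$. Put $\theta=v\cdot du$, $a_j=e_j\cdot du$ and $b_j=e_j\cdot dv$. With $z=F_\zeta$ and $\phi=s\zeta/2$ we have
\[
dz=(\theta+d\phi)(-u\sin\phi+v\cos\phi)+\sum_{j=2,3}(a_j\cos\phi+b_j\sin\phi)\,e_j .
\]
Writing $A=a_2\wedge a_3$, $B=b_2\wedge b_3$ and $C=a_2\wedge b_3+b_2\wedge a_3$, we get
\[
F_\zeta^*\Theta=\frac12\Big(\theta+\frac\zeta2\,ds\Big)\wedge\big(A+B+\cos(s\zeta)\,(A-B)+\sin(s\zeta)\,C\big).
\]
Setting $s=1$, we see that $\Psi_{t,\zeta}|_M$ depends only on the real parts of $t$, $t\cos\zeta$ and $t\sin\zeta$.

The group $H_3(Z,M)$ is generated by a fibre $D$ of $Z\to S^3$. On $D$ the forms $\theta$, $A$ and $C$ vanish, and $B$ is the area form of the unit $2$-sphere. So, with suitable orientations of $D$ and of the zero section,
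\begin{equation}\label{eq-periods}
\int_DF_\zeta^*\Theta=\pi(\zeta-\sin\zeta),\qquad\int_{S^3}F_\zeta^*\Theta=2\pi^2 .
\end{equation}
Hence the enhanced boundary value of $\Psi_{t,\zeta}$ depends only on
\[
\Pi(t,\zeta)=\Re\,(t,\ t\cos\zeta,\ t\sin\zeta,\ t\zeta)\in\bR^4 .
\]
Write $t=x+iy$. For integers $k$ we have
\begin{equation}\label{eq-monodromy}
\Pi(t,\zeta+2\pi k)=\Pi(t,\zeta)+(0,0,0,2\pi kx).
\end{equation}

At $(t,\zeta)=(i,i)$ the derivative of $\Pi$ is
\[
d\Pi=\big(dx,\ \ \cosh(1)\,dx+\sinh(1)\,d\tau,\ \ -\sinh(1)\,dy-\cosh(1)\,d\eta,\ \ -dy-d\eta\big).
\]
This is invertible, so $\Pi_1,\dots,\Pi_4$ are coordinates near $(i,i)$. In these coordinates $\partial y/\partial\Pi_4=(\tanh1-1)^{-1}\neq0$ at $(i,i)$.

Given $N$, take $\epsilon>0$ small. For $k=1,\dots,N$ let $(t_k,\zeta_k)$ be the point near $(i,i)$ with
\[
\Pi(t_k,\zeta_k)=\Pi(i,i)+(\epsilon,0,0,-2\pi k\epsilon).
\]
Then $\Re t_k=\epsilon$. By \eqref{eq-monodromy}, the structures $\Psi_k=\Psi_{t_k,\,\zeta_k+2\pi k}$ all have the same enhanced boundary value. The numbers $y_k=\Im t_k$ are positive, and they are distinct because $\partial y/\partial\Pi_4\neq0$. By \eqref{eq-periods},
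\[
\int_{S^3}\hat\Psi_k=2\pi^2y_k .
\]
The zero section generates $H_3(Z;\mathbb Z)$, so the absolute value of this period is invariant under all diffeomorphisms. Thus no two of the $\Psi_k$ are related by a diffeomorphism. \qed

\subsection{An example: the Milnor fibre of a quintic}

Finally we prove Theorem \ref{thm-global} (ii). Let $f=z_0^5+z_1^5+z_2^5+z_3^5$ and $Z_t=\{f=t,\ |z|\leq1\}\subset\bC^4$. On the smooth part of $Z_t$ there is a nowhere-vanishing holomorphic $3$-form $\Omega_t=\Psi_t+i\hat\Psi_t$, defined by
\[
df\wedge\Omega_t=dz_0dz_1dz_2dz_3 .
\]
For small $t$, including $t=0$, the boundaries $\partial Z_t$ form a smooth family of strongly pseudoconvex hypersurfaces. Identify them smoothly with a fixed oriented manifold $M$, and let $\psi_t=\Psi_t|_M$. Fix $t\neq0$ so small that the line segment from $\psi_t$ to $\psi_0$ consists of strongly pseudoconvex forms. Then $Z=Z_t$ is the Milnor fibre, and $\Psi_t$ defines a point of $\cM$.

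On the cone $Z_0$ the radial field $E$ points outwards along the boundary, and $\Lie_E\Omega_0=(4-5)\Omega_0=-\Omega_0$. So $a=-(i_E\Psi_0)|_M$ satisfies $da=\psi_0$. Write $\Omega_0|_M=\theta\wedge(\alpha+i\beta_0)$. By \eqref{eq-support},
\[
a|_H=-q\alpha-p\beta_0\qquad\text{with }p>0 .
\]
Extend $a$ to a $2$-form $\tilde a$ on $Z$. The segment from $\Psi_t$ to $d\tilde a$ defines a path in $\cB$ which starts in the image of $\cM$.

Suppose that its end point were the enhanced boundary value of a Calabi-Yau structure $\Psi$ with strongly pseudoconvex boundary. Then $\Psi=d(\tilde a+\mu)$ with $\mu|_M=0$. Also $\hat\Psi|_M=\theta\wedge\beta$, where $\beta_0\cdot\beta\geq1$ by Lemma \ref{lem-compare}. Stokes' theorem now gives
\[
0<\int_Z\Psi\wedge\hat\Psi=\int_Ma\wedge\hat\Psi=-\int_Mp\,(\beta_0\cdot\beta)\,\theta\wedge\alpha^2<0,
\]
a contradiction. \qed

\end{document}
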